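\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\dist}{\operatorname{dist}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\rect}{\mathsf{rect}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Syn}{\mathsf{S}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}

\title{Sample-optimal and Nearly Proper Learning\\ of Fourier-sparse Signals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
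\maketitle

\begin{abstract}
We study the recovery of a signal $x(t)=\sum_{j=1}^k\alpha_je^{2\pi\bi f_jt}$ on a time window $[-T,T]$ from samples corrupted by noise of bounded energy. The frequencies are arbitrary points of $[-F,F]$, with no gap between them.
\begin{enumerate}
\item For any small constant relative error, the sample complexity is $\Theta(k\log(2+FT/k))$ for all $k$, $F$ and $T$. The lower bound holds for adaptive algorithms. The upper bound is achieved by a nonadaptive algorithm that runs in nearly linear time and outputs a signal with only $O(k)$ frequencies.
\item Relative error $\delta$ costs only a factor $O(\log^3(1/\delta))$ in the number of samples, if the output may be a sum of windowed exponentials.
\end{enumerate}
The best previous algorithms, by Cai, Chen, Shao, and Wang (2026), take $k\cdot(\log kFT)^{O(1)}$ samples. They either output a function that is sparse in a different basis or take exponential time.

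Our main tool is an outer function that vanishes at the frequencies of $x$. It gives the sharp leverage bound $|x(t)|^2\le O(k/\sqrt{T^2-t^2})\cdot\int_{-T}^T|x|^2$, and an approximation of $x$ by modulated polynomials of total degree $O(k)$.
\end{abstract}

\section{Introduction}
A signal is $k$-Fourier-sparse if it has the form $x(t)=\sum_{j=1}^k\alpha_je^{2\pi\bi f_jt}$ with real frequencies $f_j$. Suppose that the frequencies lie in a known band $[-F,F]$, and that we may sample $y=x+\eta$ at times of our choice in $[-T,T]$. The noise $\eta$ is an arbitrary square-integrable function, fixed before the samples are drawn. We measure it in the norm $\|g\|_{[-T,T]}:=(\int_{-T}^T|g(t)|^2\mathrm{d}t)^{1/2}$. The standard setting is $\|\eta\|^2_{[-T,T]}\le\epsilon\|x\|^2_{[-T,T]}$ for a small constant $\epsilon$.

Without a frequency gap, even exponentially small noise can hide the individual frequencies \cite{Moi15}. Chen, Kane, Price, and Song \cite{CKPS16} discovered that one can still find $\tilde x\approx x$ on the window in time $(k\log FT)^{O(1)}$. Later works \cite{CP19a,CP19b,SSWZ23} reduced the number of samples to $\tilde O(k^4)$.\footnote{The notation $\tilde O$ hides powers of $\log(2+k+FT)$.} Cai, Chen, Shao, and Wang \cite{CCSW26a} obtained $\tilde O(k^2)$ samples in exponential time and $\tilde O(k^{3.75})$ samples in polynomial time. They lowered the latter to $\tilde O(k^3)$ under a growth conjecture, which Zhang \cite{Zha26} proved.

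The state of the art is a second paper by the same four authors \cite{CCSW26b}. It gives an algorithm with $\tilde O(k)$ samples and $\tilde O(k)$ time whose output is sparse in a Haar--Fourier basis. It also gives an algorithm with Fourier-sparse output, in time $\tilde O(k)^{O(k)}$. Two questions remain. What is the exact order of the sample complexity? Can an efficient algorithm return a signal that is about as Fourier-sparse as $x$?

\subsection{Our Results}
One algorithm answers both questions up to constant factors. Running times count exact arithmetic operations, including evaluations of the exponential function.

\begin{theorem}[see Theorem~\ref{thm:main}]\label{thm:intro_main}
Fix a constant $\epsilon\in(0,1/4]$. Given any $k$, $F$ and $T$, there is an algorithm that takes $O(k\log(2+FT/k))$ nonadaptive samples of $y=x+\eta$, runs in time $\tilde O(k)$, and outputs an $O(k)$-Fourier-sparse signal $\tilde x$. With probability $0.99$,
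\[
\|\tilde x-x\|^2_{[-T,T]}\le C\big(\|\eta\|^2_{[-T,T]}+\epsilon\|x\|^2_{[-T,T]}\big),
\]
where $C$ is an absolute constant.
\end{theorem}

The frequencies of $\tilde x$ are real, but they may lie outside $[-F,F]$. The number of samples is optimal in the whole range of parameters, regardless of the running time and the form of the output.

\begin{theorem}\label{thm:lower}
Let $\epsilon\in(0,1/2]$ and $F,T>0$. Suppose that an algorithm, possibly adaptive, achieves $\|\tilde x-x\|^2_{[-T,T]}\le\|x\|^2_{[-T,T]}/20$ with probability $0.9$ whenever $\|\eta\|^2_{[-T,T]}\le\epsilon\|x\|^2_{[-T,T]}$. Then it takes $\Omega\big(k\log(2+FT/k)/\log(1/\epsilon)\big)$ samples.
\end{theorem}

For $FT\ge k^{1+\Omega(1)}$ and constant $\epsilon$, this is the bound $\Omega(k\log FT)$ quoted in \cite{CCSW26a,CCSW26b}. The two theorems also determine the sample complexity of proper learning, where the output must have $k$ frequencies. Indeed, running the proper learner of \cite{CCSW26b} on the known function $\tilde x$ needs no further samples of $y$.

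Our next result concerns high accuracy. The sparse approximations in \cite{CCSW26b} have a number of terms polynomial in the inverse error. Ours have a polylogarithmic dependence.

\begin{theorem}[see Theorem~\ref{thm:main}]\label{thm:intro_accuracy}
For any $\delta\in(0,1/2]$, there is an algorithm with $O(k\log(2+FT/k)\log^3(1/\delta))$ nonadaptive samples and $k\log^{O(1)}\frac{k+FT}{\delta}$ time that achieves $\|\tilde x-x\|_{[-T,T]}=O(\|\eta\|_{[-T,T]}+\delta\|x\|_{[-T,T]})$ with probability $0.99$. Here $\tilde x$ is a sum of $O(k\log^2(1/\delta))$ exponentials, each multiplied by a trapezoidal window.
\end{theorem}

Both sample bounds rest on a new inequality for exponential sums.

\begin{theorem}\label{thm:arcsine}
Every $k$-Fourier-sparse signal satisfies
\[
|x(t)|^2\le\frac{O(k)}{\sqrt{1-t^2}}\cdot\|x\|^2_{[-1,1]}\qquad\text{for all }|t|<1.
\]
\end{theorem}

The bound used so far is $O(k/(1-|t|))$ \cite{Erd17}. Polynomials of degree $k-1$ are limits of $k$-Fourier-sparse signals. Hence the classical estimate of the Legendre Christoffel function shows that Theorem~\ref{thm:arcsine} is tight whenever $1-|t|\ge k^{-2}$. Table~\ref{tab:comparison} compares the algorithms.

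\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Results & samples & time & frequencies in the output\\
\hline
\cite{SSWZ23} & $\tilde O(k^4)$ & $\tilde O(k^{4\omega})$ & $\tilde O(k^4)$\\
\cite{CCSW26a} & $\tilde O(k^2)$ & $(kFT)^{O(k)}$ & $k$\\
\cite{CCSW26a,Zha26} & $\tilde O(k^3)$ & $\tilde O(k^{3\omega})$ & $\tilde O(k^3)$\\
\cite{CCSW26b} & $\tilde O(k)$ & $\tilde O(k)^{O(k)}$ & $k$\\
\cite{CCSW26b} & $\tilde O(k)$ & $\tilde O(k)$ & (Haar--Fourier output)\\
Theorem~\ref{thm:intro_main} & $O(k\log(2+FT/k))$ & $\tilde O(k)$ & $O(k)$\\
Theorem~\ref{thm:lower} & $\Omega(k\log(2+FT/k))$ & any & any\\
\hline
\end{tabular}
\caption{Learning without a frequency gap, for constant $\epsilon$. Here $\omega$ is the matrix multiplication exponent. A modulated polynomial of degree $d$ counts as $d+1$ frequencies.}\label{tab:comparison}
\end{table}

\subsection{Related Works}
\paragraph{Discrete sparse Fourier transforms.}
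For signals of length $N$, Indyk and Kapralov \cite{IK14} achieved $O(k\log N)$ samples, and Kapralov \cite{Kap17} did so in sublinear time. We need a variant with $\log(N/k)$ in place of $\log N$ and an error bound in expectation. Appendix~\ref{sec:recovery} assembles it from the hashing and voting techniques of \cite{GGIMS02,HIKP12}. For adaptive algorithms, \cite{HIKP12} proved the lower bound $\Omega(k\log(N/k)/\log\log N)$. Our lower bound avoids the $\log\log$ loss by using a rounding error as the noise.

\paragraph{Interpolating Fourier-sparse signals.}
The closest work is \cite{CCSW26b}. It introduced the plan of approximating all $k$-Fourier-sparse signals sparsely in one fixed system and then calling a discrete sparse Fourier transform. We follow this plan with a different system and a different sparsity proof. Li, Liu, and Moitra \cite{LLM22} obtained $\tilde O(k)$ output frequencies in polynomial time, with a guarantee on a shorter interval $[-(1-c)T,(1-c)T]$. To our knowledge, no efficient algorithm was known to achieve this on the whole window.

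\paragraph{Shift-invariant subspaces.}
Harchaoui, Juditsky, Nemirovski, and Ostrovskii \cite{HJNO18} and Ostrovskii \cite{Ost24} denoise fully observed sequences that satisfy an unknown linear recurrence. They use reproducing filters, and they cut the window into geometrically shrinking pieces near its ends. The filter in Lemma~\ref{lem:filter} is a continuous form of the one that Ostrovskii builds from the Christoffel function. We also apply it to subspaces that are not shift-invariant.

\paragraph{Exponential sums and Hardy spaces.}
Erd\'elyi \cite{Erd17} bounds exponential sums inside the window, and Zhang \cite{Zha26} bounds them outside it. Our proofs use neither result. Lemma~\ref{lem:green} is a relative of the area inequalities of Axler, Chang, and Sarason \cite{ACS78} and Cohn \cite{Coh86}. We prove it directly, by a Green's formula argument in the style of Uchiyama's lemma \cite{Nik86}. The random rounding in Section~\ref{sec:proper} is Maurey's empirical method \cite{Pis81}.

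\subsection{Discussion}
For constant $\epsilon$, Theorem~\ref{thm:intro_main} is optimal up to constant factors in samples and output size, and up to logarithmic factors in time. We do not settle the following questions.
\begin{enumerate}
\item Can a polynomial-time algorithm output exactly $k$ frequencies?
\item What is the right dependence on the error $\delta$? Our Fourier-sparse output has $k\cdot\delta^{-O(1)}$ frequencies, and our two sample bounds differ by a power of $\log(1/\delta)$.
\item Can the algorithm be implemented with a nearly linear number of bit operations?
\end{enumerate}

\paragraph{Organization.}
Section~\ref{sec:prel} sets up the tools, and Section~\ref{sec:overview} outlines the argument. Section~\ref{sec:leverage} proves Theorem~\ref{thm:arcsine}. Sections~\ref{sec:sparsity} and~\ref{sec:cover} prove the two structural results, which control the number of samples and the size of the output. Section~\ref{sec:main} gives the algorithms and the lower bound.

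\section{Preliminaries}\label{sec:prel}
Most of the analysis takes place near an endpoint of the window. We therefore change time affinely so that \emph{the window is $[0,2]$}, and we write $F$ for the new bandlimit $FT$. For a signal, $\|\cdot\|_I$ is the $L^2$ norm on $I$, and $\|\cdot\|:=\|\cdot\|_{[0,2]}$. For a vector, $\|\cdot\|$ is the Euclidean norm. We write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$.

Let $e_\xi(t):=e^{2\pi\bi\xi t}$ and $\wh g(\xi):=\int g\,\overline{e_\xi}$. We may assume that $f_1,\dots,f_k$ are distinct, and we let $V:=\mathrm{span}\{e_{f_1},\dots,e_{f_k}\}$. If $x\in V$, then every translate $x_a(t):=x(a+t)$ lies in $V$. Bernstein's inequality \cite[Chapter 11]{Boa54} states that $\sup|\wh\mu'|\le2\pi\tau\sup|\wh\mu|$ for every finite complex measure $\mu$ on $[-\tau,\tau]$.

\begin{fact}[\cite{GG13,BSS10}]\label{fact:arith}
Each of the following takes $O(n\log^2n)$ arithmetic operations: multiplying or shifting polynomials of degree $n$; evaluating such a polynomial at $n$ points; expanding a sum of $n$ partial fractions of bounded order to $n$ terms of its series at $0$; and converting a polynomial of degree $n$ from the Legendre basis to the monomial basis. By the transposition principle, the same holds for the transpose of the last map.
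\end{fact}

\paragraph{Hardy spaces.}
We write $z=\xi+\bi v$ for points of the upper half-plane and $\iint$ for the area integral over it. We identify functions in the Hardy spaces $H^2$ and $H^\infty$ with their boundary values, and $\|\cdot\|_2$ is the norm of $L^2(\R)$. We use the following standard facts \cite[Chapters I--II]{Gar07}.
\begin{itemize}
\item $L^2(\R)=H^2\oplus\overline{H^2}$. The two projections are denoted by $P_+$ and $P_-$.
\item The \emph{transform} $G(z):=\int_0^\infty\overline{g(t)}e^{2\pi\bi zt}\mathrm{d}t$ maps $L^2[0,\infty)$ isometrically onto $H^2$. The function $g$ vanishes outside $[0,a]$ exactly when $e^{2\pi\bi a\xi}\,\overline G\in H^2$. In that case $G$ is entire, and we write $G\in PW_a$.
\item A nonzero $f\in H^\infty$ is the product of an inner function and an outer function. The logarithm of the modulus of the outer factor is the Poisson integral of $\log|f|$.
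\item (Harnack) A positive harmonic function $u$ satisfies $u(z)\le\frac{|z-\overline{z'}|^2}{\Im z\,\Im z'}\,u(z')$.
\end{itemize}

\paragraph{Filters from subspaces.}
The next lemma averages a projection over all positions of a short interval; compare \cite{Ost24}.

\begin{lemma}\label{lem:filter}
Let $U$ be a $d$-dimensional subspace of $V$, viewed inside $L^2[0,\tau]$. There is a continuous function $\phi$ supported in $[-\tau,\tau]$ with the following properties.
\begin{enumerate}
\item $0\le\wh\phi\le1$, and $\wh\phi(\xi)=1$ if $e_\xi\in U$.
\item $\int\wh\phi=d/\tau$, and $\sum_{n\in\Z}\wh\phi(n/P)=Pd/\tau$ for every $P\ge\tau$.
\item $\|x-\phi*x\|^2_{[\alpha,\beta]}\le\frac1\tau\int_{\alpha-\tau}^\beta\dist(x_a,U)^2\,\mathrm{d}a$, with the distance taken in $L^2[0,\tau]$.
\item $\wh\phi(\xi)\le\frac{k}{\tau(|\xi|-F)}$ for $|\xi|>F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Pi$ be the orthogonal projection of $L^2[0,\tau]$ onto $U$. Let $u_1,\dots,u_d$ be an orthonormal basis of $U$, extended by zero outside $[0,\tau]$. Put $\phi:=\frac1\tau\sum_ju_j*\overline{u_j(-\cdot)}$. Then
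\[
\wh\phi(\xi)=\frac1\tau\sum_j|\wh{u_j}(\xi)|^2=\frac1\tau\|\Pi e_\xi\|^2_{[0,\tau]}.
\]
This gives Property 1, and Property 2 follows from the identities of Plancherel and Parseval. Expanding the convolution gives
\[
x(t)-\phi*x(t)=\frac1\tau\int_{t-\tau}^t(x_a-\Pi x_a)(t-a)\,\mathrm{d}a.
\]
Property 3 follows by Cauchy--Schwarz and integration in $t$.

For Property 4, let $Z$ be a sum of $k$ independent variables, the $j$th uniform on $\{0,\frac1{2|\xi-f_j|}\}$. Then $\E e^{2\pi\bi(\xi-f_j)Z}=0$ for each $j$, and $0\le Z\le\ell:=\frac k{2(|\xi|-F)}$. We may assume $2\ell<\tau$. The function $\psi(t):=\Pr[Z\le t\le Z+\tau-\ell]$ is supported in $[0,\tau]$ and equals $1$ on $[\ell,\tau-\ell]$. Moreover, $\psi e_\xi$ is orthogonal to every $e_{f_j}$. Hence $\|\Pi e_\xi\|^2_{[0,\tau]}\le\|1-\psi\|^2_{[0,\tau]}\le2\ell$.
\end{proof}

\paragraph{Tiles.}
Fix an integer $L\ge4$, which controls the accuracy. Let $\rect_a$ be the uniform density on $[-a/2,a/2]$, and let
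\[
w:=\mathbf 1_{[13/16,\,35/16]}*\rect_{1/(8L)}^{*L}.
\]
Then $0\le w\le1$, $w=1$ on $[7/8,17/8]$, and $w=0$ outside $[3/4,9/4]$. Its first three derivatives are continuous and bounded by $O(L^3)$.

A \emph{tile} is a pair $(s,n)$ of integers with $s\ge1$. We always write $h:=2^{-s}$, and we define
\[
J_s:=[h/2,5h/2],\qquad w_s(t):=w(t/h),\qquad e_{s,n}:=(2h)^{-1/2}e_{n/(2h)},\qquad b_{s,n}:=\langle x,w_se_{s,n}\rangle.
\]
The row $b_s=(b_{s,n})_n$ lists the coefficients of $w_sx$ in the orthonormal basis $(e_{s,n})_n$ of $L^2(J_s)$. Every $J_s$ lies in $[0,5/4]$, and each point belongs to at most three of them.

Let $\rho$ equal $1$ on $[0,15/16]$, vanish on $[17/16,\infty)$, and be linear in between. The trapezoids $\chi_s(t):=\rho(2^{s-1}t)-\rho(2^st)$ sum to $\rho$ for $t>0$, and $\chi_sw_s=\chi_s$. For a vector $a$ indexed by tiles, put $\Syn a:=\sum_{s,n}a_{s,n}\chi_se_{s,n}$. Then
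\begin{equation}\label{eq:frame}
\|b\|^2\le3\|x\|^2,\qquad\|\Syn a\|^2\le3\|a\|^2,\qquad\Syn b=\rho x.
\end{equation}
We have $\rho(t)+\rho(2-t)=1$, and $x(2-t)$ is also $k$-Fourier-sparse with bandlimit $F$. So it suffices to learn $\rho x$ and then repeat the procedure for the reflected observation.

\section{Overview}\label{sec:overview}
\paragraph{The number of samples.}
On each interval $J_s$, Lemma~\ref{lem:filter} with $U=V$ shows that $w_sx$ is close to a periodic signal with $O(k)$ terms. A discrete algorithm can learn such a signal. But about $\log k$ scales can carry energy, so this argument loses a logarithm.

The loss disappears because the frequencies are real. Theorem~\ref{thm:arcsine} implies that only about $k\sqrt h$ dimensions of $V$ are visible within distance $h$ of an endpoint. We build the filter from these dimensions alone. The sparsity at scale $s$ then decays like $s^22^{-s/2}k$, and the sum over all scales is $O(k)$.

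\paragraph{The size of the output.}
We represent the tile $(s,n)$ by the point
\[
z_{s,n}:=(n/2+\bi)/h
\]
of the upper half-plane. Its real part is the frequency of the tile, and its imaginary part is the inverse duration. A polynomial of degree $r$ can oscillate at frequency about $r/\sqrt h$ at distance $h$ from an endpoint. This motivates a definition. A \emph{block} is a pair $(c,r)$ with $c\in\R$ and $r\ge1$. Its \emph{cost} is $r$, and it \emph{covers} a point $z$ with $\Im z\ge1$ if
\[
|z-c|\le r\sqrt{\Im z}.
\]
A block covers a tile if it covers $z_{s,n}$. Any combination of the tiles covered by $(c,r)$ is close to $e_c$ times a polynomial of degree $O(r)$. So we want blocks of total cost $O(k)$ that cover most of the energy of $b$. Each block has to serve many scales at once, since covering the scales separately would again lose a logarithm.

\paragraph{An outer function.}
Both tasks are solved by one outer function $E$ that vanishes at $f_1,\dots,f_k$. Write $|E(z)|^2=e^{-u(z)}$. We show that $x$ has little energy on the tiles where $u$ is small. We also construct random blocks, of expected total cost $O(k)$, that miss each point $z$ with probability at most $e^{-u(z)}$. Together these facts give the cover. A block meets the line $\Im z=v$ in a set of length at most $2r\sqrt v$, so the same random blocks give the square root in Theorem~\ref{thm:arcsine}.

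\section{Leverage of Fourier-sparse Signals}\label{sec:leverage}
Let $\cK_\ell(t):=\sup_{0\ne x\in V}|x(t)|^2/\|x\|^2_{[0,\ell]}$. Equivalently, $\cK_\ell=\sum_j|u_j|^2$ for an orthonormal basis $(u_j)$ of $V$ in $L^2[0,\ell]$. The main result of this section does not involve the bandlimit.

\begin{theorem}\label{thm:trace}
For $0<\tau\le\ell$, we have $\int_0^\tau\cK_\ell(t)\,\mathrm{d}t\lesssim k\sqrt{\tau/\ell}$.
\end{theorem}

\begin{proofof}{Theorem~\ref{thm:arcsine}}
We work on $[0,2]$. By reflection we may assume $0<t\le1$. For every $a\in[0,t]$,
\[
|x(t)|^2=|x_{t-a}(a)|^2\le\cK_1(a)\,\|x_{t-a}\|^2_{[0,1]}\le\cK_1(a)\,\|x\|^2.
\]
Averaging over $a$ and applying Theorem~\ref{thm:trace} gives $|x(t)|^2\lesssim k\,t^{-1/2}\|x\|^2$.
\end{proofof}

\subsection{The Outer Function}
Let $\phi$ be the filter of Lemma~\ref{lem:filter} for $U=V$ and $\tau=1/2$, and put $\Phi:=1-\wh\phi$. This function is entire. On the real line,
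\[
0\le\Phi\le1,\qquad\Phi(f_j)=0,\qquad\int(1-\Phi)=2k,\qquad\lim_{|\xi|\to\infty}\Phi(\xi)=1.
\]
Since $\phi$ is supported in $[-1/2,1/2]$, the function $e^{\pi\bi z}\Phi(z)$ lies in $H^\infty$. We factor it as $\Theta E^2$, with $\Theta$ inner and $E$ outer. Then $|E|^2=e^{-u}$, where
\[
u(c):=-\ln\Phi(c)\ge0\quad(c\in\R),\qquad u(z):=\frac1\pi\int\frac{\Im z}{|z-c|^2}\,u(c)\,\mathrm{d}c\quad(\Im z>0).
\]
Since $|\Theta|\le1$ in the half-plane and $\Phi=E\overline E$ on $\R$, we get
\begin{equation}\label{eq:outer}
\ln|\Phi(z)|\le\pi\Im z-u(z)\quad(\Im z>0),\qquad e^{\pi\bi\xi}\,\overline{E}=\Theta E\in H^\infty.
\end{equation}

For $g\in L^2[0,\infty)$ with transform $G$, define $q(g):=\|G\|_2^2-\|P_+(\overline EG)\|_2^2$. This is a bounded Hermitian form, and it is nonnegative because $|E|\le1$.

\begin{lemma}\label{lem:form}
For all $x\in V$ and $g\in L^2[0,3/2]$, we have $|\langle x,g\rangle|^2\le q(g)\,\|x\|^2$.
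\end{lemma}
\begin{proof}
Let $Q:=P_+(\overline EG)$. We have $e^{3\pi\bi\xi}E\overline G\in H^2$ and $\overline{P_-(\overline EG)}\in H^2$, so $Q\in PW_{3/2}$. By \eqref{eq:outer},
\[
e^{4\pi\bi\xi}\,\overline{EQ}=\Theta E\cdot e^{3\pi\bi\xi}\,\overline Q\in H^2,
\]
so $EQ\in PW_2$. The entire function $EQ$ satisfies $|EQ|^2=\Phi|Q|^2$ on $\R$, and therefore vanishes at each $f_j$. Let $r\in L^2[0,2]$ have transform $G-EQ$. Then
\[
\langle x,g\rangle=\sum_j\alpha_jG(f_j)=\sum_j\alpha_j(G-EQ)(f_j)=\langle x,r\rangle.
\]
Finally, $\|r\|^2=\|G\|_2^2-2\|Q\|_2^2+\|EQ\|_2^2\le q(g)$.
\end{proof}

\subsection{Random Blocks}
\begin{lemma}\label{lem:blocks}
For every $\kappa\ge1$ there is a random finite family of blocks, of expected total cost $O(\kappa k)$, such that each point $z$ with $\Im z\ge1$ is uncovered with probability at most $e^{-\kappa u(z)}$.
\end{lemma}
\begin{proof}
The set $\Omega:=\{c\in\R:\Phi(c)<1/2\}$ is a finite union of open intervals of total length at most $4k$. Outside $\Omega$ we have $u\le2(1-\Phi)$, so $\int_{\R\setminus\Omega}u\le4k$.

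Let $\Gamma$ be a component of $\Omega$, with length $\lambda$ and an endpoint $c_\Gamma$. Consider the circle of radius $\lambda$ around $c_\Gamma$. By subharmonicity, the mean of $\ln|\Phi|$ on it is at least $\ln\Phi(c_\Gamma)=-\ln2$. By \eqref{eq:outer} and the symmetry $\Phi(\bar z)=\overline{\Phi(z)}$, we have $\ln|\Phi|\le\pi\lambda$ on the whole circle. Two thirds of the circle satisfy $|\Im z|\ge\lambda/2$. So the circle has a point $z$ with
\[
\Im z\ge\lambda/2\qquad\text{and}\qquad\ln|\Phi(z)|\ge-\tfrac32\ln2-\tfrac\pi2\lambda.
\]
By \eqref{eq:outer}, $u(z)\lesssim1+\lambda$. The Poisson kernel of $z$ is at least $1/(8\pi\lambda)$ on $\Gamma$. Hence $\int_\Gamma u\lesssim\lambda(1+\lambda)$.

Put $\ell(c):=\max\{1,|\Gamma|\}$ for $c$ in a component $\Gamma$, and $\ell(c):=1$ outside $\Omega$. We have shown that $u$ is integrable on $\R$ and that
\begin{equation}\label{eq:mass}
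\int\frac{u(c)}{\ell(c)}\,\mathrm{d}c\lesssim k.
\end{equation}

Draw blocks from the Poisson process on $\R\times[1,\infty)$ with intensity $\frac{2\kappa}\pi u(c)\,r^{-3}\,\mathrm{d}c\,\mathrm{d}r$. A block $(c,r)$ covers $z$ when $r\ge|z-c|/\sqrt{\Im z}$, and this threshold is at least $1$. So the number of blocks that cover $z$ is Poisson with mean
\[
\frac\kappa\pi\int\frac{\Im z}{|z-c|^2}\,u(c)\,\mathrm{d}c=\kappa u(z).
\]
Now delete all blocks with $r<\ell(c)$, and add the block $(c_\Gamma,2|\Gamma|)$ for each component with $|\Gamma|>1$. No point becomes uncovered. Indeed, if a deleted block with $c\in\Gamma$ covers $z$, then $|z-c_\Gamma|\le r\sqrt{\Im z}+|\Gamma|\le2|\Gamma|\sqrt{\Im z}$. The expected total cost is now at most $8k+\frac{2\kappa}\pi\int u/\ell$, which is $O(\kappa k)$ by \eqref{eq:mass}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:trace}}
By rescaling we may take $\ell=2$. Since $\int_0^2\cK_2=k$, we may assume $\tau\le1$. Put $v:=1/\tau$. A block of cost $r$ covers a set of length at most $2r\sqrt v$ on the line $\Im z=v$. So Lemma~\ref{lem:blocks} with $\kappa=1$ gives
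\begin{equation}\label{eq:line}
\int\big(1-|E(\xi+\bi v)|^2\big)\,\mathrm{d}\xi\lesssim k\sqrt v.
\end{equation}
For $z=\xi+\bi v$, let $g_z(t):=e^{2\pi\bi zt}$ on $[0,\infty)$. Its transform $G_z$ is the reproducing kernel of $H^2$ at $z$. Therefore $P_+(\overline EG_z)=\overline{E(z)}G_z$, and $q(g_z)=(1-|E(z)|^2)/(4\pi v)$.

Write $q(g)=\|Ag\|^2_{[0,\infty)}$ with $A$ bounded and self-adjoint. By Lemma~\ref{lem:form}, the projection of any $g\in L^2[0,\tau]$ onto $V\subset L^2[0,2]$ has squared norm at most $q(g)$. Summing over an orthonormal basis of $L^2[0,\tau]$ bounds $\int_0^\tau\cK_2$ by the squared Hilbert--Schmidt norm of $A\mathbf 1_{[0,\tau]}$. The adjoint $\mathbf 1_{[0,\tau]}A$ has the same norm. So for an orthonormal basis $(\varphi_i)$ of $L^2[0,\infty)$, Plancherel's identity gives
\begin{align*}
\int_0^\tau\cK_2&\le\sum_i\|A\varphi_i\|^2_{[0,\tau]}\le e^{4\pi}\sum_i\|e^{-2\pi vt}A\varphi_i\|^2_{[0,\infty)}\\
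&=e^{4\pi}\sum_i\int|\langle A\varphi_i,g_{\xi+\bi v}\rangle|^2\,\mathrm{d}\xi=e^{4\pi}\int q(g_{\xi+\bi v})\,\mathrm{d}\xi.
\end{align*}
By \eqref{eq:line}, the last expression is $O(k/\sqrt v)=O(k\sqrt\tau)$.\qed

\section{Sparsity at Each Scale}\label{sec:sparsity}
This section shows that the rows of $b$ are nearly sparse, with sparsities that do not depend on $x$. Define
\[
d_s:=\min\big\{k,\lfloor8^Ls^22^{-s/2}k\rfloor\big\},\qquad K_s:=2048\,L\,d_s,\qquad n_0:=F+32kL.
\]
Only $O(L+\log k)$ of the numbers $d_s$ are nonzero, and
\begin{equation}\label{eq:sum_d}
\sum_sd_s\le\sum_s\sqrt{kd_s}\le k\sum_s\min\{1,8^{L/2}s2^{-s/4}\}\lesssim kL.
\end{equation}

\begin{theorem}\label{thm:sparsity}
There is a vector $p$ with $\|p-b\|\lesssim2^{-L}\|x\|$ such that each row $p_s$ has at most $K_s$ nonzero entries, all with $|n|\le n_0$.
\end{theorem}
\begin{proof}
Fix $s$ and put $\tau:=h/(4L)$.

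\emph{The filter.} Consider the restriction map from $(V,\|\cdot\|_{[0,1/2]})$ to $L^2[0,\tau]$. Its squared singular values sum to $\int_0^\tau\cK_{1/2}$, which is $O(k\sqrt h)$ by Theorem~\ref{thm:trace}. Let $U$ be the span of its top $d_s$ left singular vectors. For $a\in J_s$ we have $\|x_a\|_{[0,1/2]}\le\|x\|$. If $d_s=k$, then $\dist(x_a,U)=0$. Otherwise
\[
\dist(x_a,U)^2\lesssim\frac{k\sqrt h}{d_s+1}\|x\|^2\le8^{-L}s^{-2}\|x\|^2.
\]
Let $\phi$ be the filter of $U$ from Lemma~\ref{lem:filter}. We have $x-\phi^{*L}*x=\sum_{i=0}^{L-1}\phi^{*i}*(x-\phi*x)$. On the support of $w_s$, the right side depends only on the values of $x-\phi*x$ in $J':=[h/2+\tau,5h/2-\tau]$. Convolution with $\phi$ is a contraction of $L^2(\R)$. So Property 3 gives
\begin{equation}\label{eq:reproduce}
\|w_s(x-\phi^{*L}*x)\|^2\le L^2\|x-\phi*x\|^2_{J'}\lesssim L^38^{-L}s^{-2}\|x\|^2\lesssim4^{-L}s^{-2}\|x\|^2.
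\end{equation}

\emph{The approximation.} Let $X$ be the $2h$-periodic function that agrees with $x$ on $J_s$. Since $\phi^{*L}$ is supported in $[-h/4,h/4]$, we have $\phi^{*L}*x=\phi^{*L}*X$ on the support of $w_s$. The convolution multiplies the $n$th Fourier coefficient of $X$ by $\mu_n^L$, where $\mu_n:=\wh\phi(n/(2h))$. Let $A:=\{n:\mu_n>1/2\}$, and let $g$ be the part of $\phi^{*L}*X$ with indices in $A$. Then
\[
\|g\|_{J_s}\le\|x\|_{J_s}\qquad\text{and}\qquad\|\phi^{*L}*X-g\|_{J_s}\le2^{-L}\|x\|_{J_s}.
\]
In the Fourier series of $w_s$ on $J_s$, the coefficient of $e_{n/(2h)}$ has modulus at most $\frac1{\pi|n|}\big(\frac{16L}{\pi|n|}\big)^L$. So the partial sum $w_s^\circ$ over $|n|\le16L$ satisfies $|w_s-w_s^\circ|\le2^{-L}$ on $J_s$. Let $p_s$ list the coefficients of $w_s^\circ g$ in the basis $(e_{s,n})_n$. Then
\[
\|b_s-p_s\|=\|w_sx-w_s^\circ g\|_{J_s}\le\|w_s(x-\phi^{*L}*x)\|+2\cdot2^{-L}\|x\|_{J_s}.
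\]
Squaring, summing over $s$ and using \eqref{eq:reproduce} proves the error bound.

\emph{The support.} The row $p_s$ is supported in $A+\{-16L,\dots,16L\}$. By Property 4, every $n\in A$ has $|n|\le2h(F+2k/\tau)\le F+16kL$. This gives the bound $n_0$.

Bernstein's inequality for $\wh\phi-1/2$ gives $|\mu_{n+1}-\mu_n|\le\pi/(8L)$. Hence $\mu_n>1/4$ on the set $A':=A+\{0,\dots,\lfloor L/2\rfloor\}$. By Property 2, $\sum_n\mu_n=8Ld_s$, so $|A'|\le32Ld_s$. The support of $p_s$ is contained in $64$ translates of $A'$.
\end{proof}

\section{Covering the Energy by Blocks}\label{sec:cover}
The main result of this section is the following.

\begin{theorem}\label{thm:cover}
For every $\delta\in(0,1)$ there is a family of blocks of total cost $O(L^{12}\delta^{-4}k)$ such that the uncovered tiles satisfy $\sum|b_{s,n}|^2\lesssim\delta^2\|x\|^2$.
\end{theorem}

It follows from a weighted Bessel inequality, which says that $x$ has little energy where $u$ is small. Its constant does not depend on the number of scales.

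\begin{lemma}\label{lem:bessel}
$\sum_{s,n}|b_{s,n}|^2\,u(z_{s,n})^{-1/2}\lesssim L^6\|x\|^2$.
\end{lemma}

\begin{proofof}{Theorem~\ref{thm:cover}}
Apply Lemma~\ref{lem:blocks} with $\kappa:=L^{12}\delta^{-4}$. Since $e^{-\kappa u}\le(\kappa u)^{-1/2}$, Lemma~\ref{lem:bessel} bounds the expected uncovered energy by $O(\kappa^{-1/2}L^6\|x\|^2)=O(\delta^2\|x\|^2)$. By Markov's inequality, some outcome has both its cost and its uncovered energy at most three times their expectations.
\end{proofof}

It remains to prove Lemma~\ref{lem:bessel}. Fix $\theta\in(0,1)$ and put $W:=\theta+1-|E|^2$, so that $\theta\le W\le2$. No implicit constant in the two inequalities below depends on $\theta$.

\subsection{An Area Inequality}
\begin{lemma}\label{lem:green}
If $g\in L^2[0,\infty)$ has transform $G$, then $q(g)\lesssim\cD(G):=\iint W^{1/2}|G'|^2\,v$.
\end{lemma}
\begin{proof}
We apply Green's formula to functions $\Psi$ of the form $W^{1/2}|G|^2$ or $GH\overline E$, where $G,H\in H^2$. Cauchy's estimates give $|E^{(j)}|=O(v^{-j})$. By Plancherel, $\|G^{(j)}(\cdot+\bi v)\|_2$ is $O(v^{-j})$ for all $v$ and $o(v^{-j})$ as $v\to\infty$, and likewise for $H$. Hence $m(v):=\int\Psi(\xi+\bi v)\,\mathrm{d}\xi$ satisfies $m''(v)=\int\Delta\Psi\,\mathrm{d}\xi$, and both $m(v)$ and $vm'(v)$ tend to $0$ as $v\to\infty$. So for every $v_0>0$,
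\begin{equation}\label{eq:green}
m(v_0)=\int_{v_0}^\infty(v-v_0)\int\Delta\Psi(\xi+\bi v)\,\mathrm{d}\xi\,\mathrm{d}v.
\end{equation}

First take $\Psi=W^{1/2}|G|^2$. Since $\Delta=4\partial\bar\partial$ and $\partial\bar\partial W=-|E'|^2$,
\begin{align*}
\tfrac14\Delta\Psi&=-\tfrac12W^{-1/2}|E'G|^2-\tfrac14W^{-3/2}|G\,\partial W|^2+W^{-1/2}\Re\big(G\,\partial W\,\overline{G'}\big)+W^{1/2}|G'|^2\\
&\le-\tfrac12W^{-1/2}|E'G|^2+2W^{1/2}|G'|^2.
\end{align*}
The last step applies $\alpha\beta\le\alpha^2/4+\beta^2$ to the cross term. Let $v_0\to0$ in \eqref{eq:green}. By Fatou's lemma, every $G\in H^2$ satisfies
\begin{equation}\label{eq:uchiyama}
\int_\R W^{1/2}|G|^2+2\iint W^{-1/2}|E'G|^2\,v\le8\,\cD(G).
\end{equation}

Now write
\[
q(g)=\int_\R(1-|E|^2)|G|^2+\|P_-(\overline EG)\|_2^2.
\]
The first term is at most $8\cD(G)$ by \eqref{eq:uchiyama}. The norm $\|P_-(\overline EG)\|_2$ is the supremum of $|\int_\R GH\overline E|$ over $H\in H^2$ with $\|H\|_2=1$. For such $H$, Plancherel gives $\iint|H'|^2v=1/4$, and so $\cD(H)\le1$. Apply \eqref{eq:green} to $\Psi=GH\overline E$, whose Laplacian is $4(GH)'\overline{E'}$. Letting $v_0\to0$, we obtain
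\begin{align*}
\Big|\int_\R GH\overline E\Big|&\le4\iint|G'|\,|E'H|\,v+4\iint|E'G|\,|H'|\,v\\
&\le4\,\cD(G)^{1/2}\Big(\iint W^{-1/2}|E'H|^2v\Big)^{1/2}+2\Big(\iint|E'G|^2v\Big)^{1/2}.
\end{align*}
Both terms are $O(\cD(G)^{1/2})$, by \eqref{eq:uchiyama} for $H$ and for $G$ and the bound $W\le2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:bessel}}
Let $G_{s,n}$ be the transform of $w_se_{s,n}$, and put $W_{s,n}:=W(z_{s,n})$. In the coordinate $\zeta:=hz-n/2$,
\[
G_{s,n}'(z)=\sqrt2\,\pi\bi\,h^{3/2}\int_{3/4}^{9/4}t\,w(t)\,e^{2\pi\bi\zeta t}\,\mathrm{d}t.
\]
We estimate this directly when $|\zeta|\le1$, and integrate by parts three times otherwise. This gives
\begin{equation}\label{eq:decay}
|G_{s,n}'(z)|\lesssim L^3h^{3/2}\,e^{-\Im\zeta}\,(1+|\zeta|)^{-3}.
\end{equation}
Summing over $n$ and then over the dyadic values of $h$, we get
\begin{equation}\label{eq:schur1}
\sum_{s,n}h^{-1/2}|G_{s,n}'(z)|\lesssim L^3\sum_sh\,e^{-hv}\lesssim L^3/v.
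\end{equation}
Harnack's inequality gives $u(z)\le\beta u(z_{s,n})$ with $\beta:=|\zeta+\bi|^2/\Im\zeta\ge1$. Since $1-e^{-\beta u}\le\beta(1-e^{-u})$, it follows that $W(z)\le\beta W_{s,n}$. So \eqref{eq:decay} and a change of variables yield
\begin{equation}\label{eq:schur2}
\iint W^{1/2}h^{1/2}|G_{s,n}'|\lesssim L^3W_{s,n}^{1/2}\iint\frac{e^{-\Im\zeta}}{(1+|\zeta|)^2\sqrt{\Im\zeta}}\,\mathrm{d}A(\zeta)\lesssim L^3W_{s,n}^{1/2}.
\end{equation}

Let $g:=\sum a_{s,n}w_se_{s,n}$ be a finite sum, and let $G$ be its transform. By Cauchy--Schwarz and \eqref{eq:schur1},
\[
v\,|G'(z)|^2\lesssim L^3\sum|a_{s,n}|^2h^{1/2}|G'_{s,n}(z)|.
\]
Then \eqref{eq:schur2} gives $\cD(G)\lesssim L^6\sum|a_{s,n}|^2W_{s,n}^{1/2}$. The function $g$ is supported in $[0,3/2]$, so Lemmas~\ref{lem:form} and~\ref{lem:green} imply
\[
\Big|\sum\overline{a_{s,n}}\,b_{s,n}\Big|^2=|\langle x,g\rangle|^2\lesssim L^6\|x\|^2\sum|a_{s,n}|^2W_{s,n}^{1/2}.
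\]
Choose $a_{s,n}=b_{s,n}W_{s,n}^{-1/2}$ on an arbitrary finite set of tiles. This gives $\sum|b_{s,n}|^2W_{s,n}^{-1/2}\lesssim L^6\|x\|^2$. Finally, use $W\le\theta+u$ and let $\theta\to0$.\qed

\section{Main Results}\label{sec:main}
The next theorem contains Theorem~\ref{thm:intro_accuracy}. With $\delta=\sqrt\epsilon$, it also gives Theorem~\ref{thm:intro_main}.

\begin{theorem}\label{thm:main}
Let $\delta\in(0,1/2]$. From $O(k\log(2+F/k)\log^3(1/\delta))$ nonadaptive samples of $y=x+\eta$, one can compute $\tilde x$ such that $\|\tilde x-x\|\lesssim\|\eta\|+\delta\|x\|$ with probability $0.99$. The output can take either of two forms:
\begin{enumerate}
\item a sum of $O(k\log^2(1/\delta))$ exponentials with trapezoidal windows, in time $k\log^{O(1)}\frac{k+F}\delta$;
\item an $O(k\delta^{-9})$-Fourier-sparse signal, in time $k\delta^{-9}\log^{O(1)}\frac{k+F}\delta$.
\end{enumerate}
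\end{theorem}

All samples are taken by the following subroutine, which is proved in Appendix~\ref{sec:recovery}.

\begin{lemma}\label{lem:recovery}
Let $g\in L^2(J)$ have coefficient vector $a$ in the basis $(|J|^{-1/2}e_{n/|J|})_{n\in\Z}$ of an interval $J$. Given $K,n_0,L\ge1$, an algorithm takes $O(LK\log(2+n_0/K))$ nonadaptive samples of $g$ and spends $O(\log^2(K+n_0))$ time per sample. It outputs a $K$-sparse vector $\tilde p$. For every $K$-sparse $p$ supported in $[-n_0,n_0]$,
\[
\E\|\tilde p-p\|^2\lesssim\|a-p\|^2+4^{-L}\|p\|^2.
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}, Part 1}
Let $L:=\lceil\log_2(1/\delta)\rceil+3$. For each $s$ with $d_s\ge1$, apply Lemma~\ref{lem:recovery} to $w_sy$ on $J_s$, with parameters $K_s$, $n_0$ and $L$. Call the result $\tilde b_s$, and set the other rows of $\tilde b$ to zero.

We have $n_0/K_s\le(F+k)/d_s$ and $d_s(1+\ln(k/d_s))\le2\sqrt{kd_s}$. So by \eqref{eq:sum_d}, the number of samples is at most a constant times
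\[
L^2\sum_{s:\,d_s\ge1}d_s\big(\log(2+F/k)+\log(k/d_s)\big)\lesssim L^3k\log(2+F/k).
\]
The vector $\tilde b$ has at most $\sum_sK_s=O(kL^2)$ nonzero entries. Evaluating the spline $w$ takes $L^{O(1)}$ operations, so the time bound follows.

Let $p$ be the vector of Theorem~\ref{thm:sparsity}. Its rows with $d_s=0$ vanish. The coefficient vector of $w_sy$ is at distance $\|w_s\eta\|$ from $b_s$, and $\sum_s\|w_s\eta\|^2\le3\|\eta\|^2$. Summing Lemma~\ref{lem:recovery} over $s$ gives
\begin{equation}\label{eq:estimate}
\E\|\tilde b-b\|^2\lesssim\|\eta\|^2+\|b-p\|^2+4^{-L}\|p\|^2\lesssim\|\eta\|^2+\delta^2\|x\|^2.
\end{equation}
By \eqref{eq:frame}, $\|\Syn\tilde b-\rho x\|^2\le3\|\tilde b-b\|^2$. We treat the reflected observation in the same way, add the two halves, and apply Markov's inequality.\qed

\subsection{Proof of Theorem~\ref{thm:main}, Part 2}\label{sec:proper}
We convert $\tilde b$ into a Fourier-sparse signal without taking more samples. Condition on $\tilde b$, and put $\mathcal E:=\|\tilde b-b\|+\delta\|x\|$. By \eqref{eq:frame}, $\delta\|\tilde b\|\lesssim\mathcal E$. If $\tilde b=0$, there is nothing to convert. Otherwise let $\mathcal T$ be its support, and let $R=O(L^{12}\delta^{-4}k)$ be the cost bound of Theorem~\ref{thm:cover}.

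\paragraph{Step 1: choosing blocks.}
A \emph{candidate} is a block $(\Re z_{s,n},r)$, where $(s,n)\in\mathcal T$ and $r\le4R$ is a power of two. Scan the candidates once, in any order. Accept a candidate of cost $r$ if the unassigned tiles of $\mathcal T$ that it covers satisfy
\[
\sum|\tilde b_{s,n}|^2\ge\frac{\delta^2r}R\,\|\tilde b\|^2,
\]
and in that case assign these tiles to it. The accepted blocks $(c_i,r_i)$ satisfy $\sum_ir_i\le R/\delta^2$. Let $a^{(i)}$ be the restriction of $\tilde b$ to the tiles assigned to block $i$. We claim that
\begin{equation}\label{eq:greedy}
\Big\|\tilde b-\sum_ia^{(i)}\Big\|\lesssim\mathcal E.
\end{equation}

Take the family of Theorem~\ref{thm:cover}. On the tiles that it does not cover, $\tilde b$ has norm $O(\mathcal E)$. Now let $(c,r)$ be a block of the family that covers some tile of $\mathcal T$, and let $z'$ be such a tile with the least imaginary part. Every other such tile $z$ satisfies
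\[
|z-\Re z'|\le|z-c|+|z'-c|\le2r\sqrt{\Im z}.
\]
So a single candidate of cost at most $4r$ covers all of them. Whether or not this candidate was accepted, its tiles have unassigned energy at most $4r\delta^2\|\tilde b\|^2/R$ at the end. Summing over the family gives at most $4\delta^2\|\tilde b\|^2$. This proves \eqref{eq:greedy}.

\paragraph{Step 2: expanding each block.}
Put $g_i:=e_{-c_i}\cdot\Syn a^{(i)}$, which is a Lipschitz function. On $J_s$ we have $t(2-t)\le5h$ and $|\chi_s'|\le8/h$. The intervals $J_s$ have bounded overlap, and the $e_{s,n}$ are orthonormal on $J_s$. Therefore
\[
\int_0^2t(2-t)|g_i'(t)|^2\,\mathrm{d}t\lesssim\sum_{s,n}h\,|z_{s,n}-c_i|^2\,|a^{(i)}_{s,n}|^2\le r_i^2\|a^{(i)}\|^2.
\]
The orthonormal Legendre polynomials $P_d$ on $[0,2]$ satisfy $-(t(2-t)P_d')'=d(d+1)P_d$. Integration by parts and Bessel's inequality show that the left side above is at least $\sum_dd(d+1)|\langle g_i,P_d\rangle|^2$.

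Let $g_{i,0}$ be the part of the Legendre series of $g_i$ with $d<r_i$. For $j\ge1$, let $g_{i,j}$ be the part with $2^{j-1}r_i\le d<2^jr_i$. Using \eqref{eq:frame} for $j=0$, we conclude that
\begin{equation}\label{eq:bands}
\|g_{i,j}\|\lesssim2^{-j}\|a^{(i)}\|\qquad\text{for all }j\ge0.
\end{equation}

\paragraph{Step 3: rounding.}
The truncation errors of different blocks need not be orthogonal, so we truncate at random. Let $j_0:=\lceil\log_2(\sqrt R/\delta^2)\rceil$. There are at most $R/\delta^2$ blocks. By \eqref{eq:bands} and Cauchy--Schwarz,
\[
\sum_i\sum_{j>j_0}\|g_{i,j}\|\lesssim2^{-j_0}\frac{\sqrt R}\delta\,\|\tilde b\|\le\delta\|\tilde b\|.
\]
For $j\le j_0$, keep each $g_{i,j}$ independently with probability $\pi_j:=\min\{1,\delta^{-2}2^{-3j/2}\}$. Let $q_i$ be the sum of $g_{i,j}/\pi_j$ over the kept indices $j$. The random signal $\sum_ie_{c_i}q_i$ has mean $\sum_i\sum_{j\le j_0}e_{c_i}g_{i,j}$. Its expected squared distance from the mean is
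\[
\sum_i\sum_{j\le j_0}\Big(\frac1{\pi_j}-1\Big)\|g_{i,j}\|^2\lesssim\delta^2\sum_i\|a^{(i)}\|^2\sum_j2^{-j/2}\lesssim\delta^2\|\tilde b\|^2.
\]
Together with \eqref{eq:frame} and \eqref{eq:greedy}, this gives
\begin{equation}\label{eq:rounded}
\E\Big\|\sum_ie_{c_i}q_i-\rho x\Big\|^2\lesssim\mathcal E^2.
\end{equation}
Let $N_i$ be the sum of $2^jr_i$ over the kept indices $j$, so that $\deg q_i<N_i$. Then
\[
\E\sum_iN_i\le\sum_ir_i\sum_j2^j\pi_j\lesssim R\delta^{-4}\lesssim k\delta^{-9}.
\]
The algorithm stops and outputs $0$ if $\sum_iN_i$ exceeds $1000$ times this bound. This happens with probability at most $0.001$.

\paragraph{Step 4: passing to exponentials.}
For $\gamma>0$, put $t_\gamma:=(e^{2\pi\bi\gamma t}-1)/(2\pi\bi\gamma)$. On $[0,2]$ we have $|t_\gamma|\le2$ and $|t_\gamma-t|\le4\pi\gamma$. If $q_i(t)=\sum_dq_{i,d}t^d$, then
\[
|q_i(t_\gamma)-q_i(t)|\le4\pi\gamma\sum_dd\,2^{d-1}|q_{i,d}|.
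\]
Choose $\gamma$ so that these bounds sum to at most $\delta\|\tilde b\|$. The signal $\sum_ie_{c_i}(t)\,q_i(t_\gamma)$ has at most $\sum_iN_i$ frequencies, and it still satisfies \eqref{eq:rounded}. We add the signal obtained for the reflected half. The error bound now follows from \eqref{eq:estimate} and Markov's inequality.

\paragraph{Running time.}
Let $S=O(L+\log k)$ be the number of scales in $\mathcal T$. There are $O(|\mathcal T|\log R)$ candidates. At each scale, a candidate covers an interval of indices $n$. So Step 1 needs $S$ range-sum queries per candidate and one deletion per tile. Each of these takes logarithmic time in a balanced search tree.

Suppose that block $i$ has $n_i$ tiles. Then $g_i$ is a sum of $O(n_i)$ terms $(\alpha+\beta t)e^{\lambda t}$, each restricted to an interval between two of the $O(S)$ breakpoints $t_l$ of the trapezoids. Hence
\[
\int g_i(t)e^{Xt}\,\mathrm{d}t=\sum_le^{t_lX}R_l(X),
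\]
where each $R_l$ is a sum of $O(n_i)$ partial fractions of order at most two. Expanding at $X=0$ gives the first $N_i$ moments of $g_i$. The transposed basis conversion turns the moments into Legendre coefficients. The basis conversion itself gives the monomial coefficients of $q_i$, and Step 4 is a scaling and a shift. By Fact~\ref{fact:arith}, block $i$ takes $O(S(n_i+N_i)\log^2(n_i+N_i))$ operations. Summing over $i$ completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:lower}}
Let $Q:=\max\{1,\lfloor F/k\rfloor\}$. We choose an orthonormal system $(u_{j,c})$ on $[0,2]$, with $1\le j\le k$ and $1\le c\le Q$. If $F\ge k$, take $u_{j,c}:=e_{(j-1)Q+c}/\sqrt2$. Otherwise $Q=1$, and we orthonormalize any $k$ distinct exponentials in the band. In both cases, $\lambda(t):=(\sum_j|u_{j,c_j}(t)|^2)^{1/2}$ is positive and does not depend on $c_1,\dots,c_k$.

Let $x:=\sum_j\sigma_ju_{j,c_j}$, where the pairs $(\sigma_j,c_j)$ are independent and uniform in $\{\pm1\}\times\{1,\dots,Q\}$. Then $x$ is $k$-Fourier-sparse, $\|x\|^2=\|\lambda\|^2=k$, and $\E|x(t)|^4\le3\lambda(t)^4$.

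Put $\beta:=\sqrt\epsilon/20$. For $|\zeta|\le1/\beta$, let $[\zeta]$ be a nearest point of $\beta(\Z+\bi\Z)$. For larger $\zeta$, let $[\zeta]:=0$. The observation is
\[
y(t):=\lambda(t)\cdot[x(t)/\lambda(t)].
\]
The fourth moment bound gives $\E|y(t)-x(t)|^2\le(\beta^2/2+3\beta^2)\lambda(t)^2$. Hence $\|y-x\|^2\le\epsilon k$ with probability at least $0.99$. We can therefore fix the coins of the algorithm so that it succeeds with probability at least $0.89$ over $x$. Each query has at most $A=O(\epsilon^{-2})$ possible answers. With $m$ queries, the algorithm has at most $A^m$ possible outputs.

If one output is correct for two signals, then their squared distance is at most $k/5$. They then differ in at most $k/10$ of the pairs $(\sigma_j,c_j)$. So one output is correct for at most a fraction
\[
\binom k{\lfloor k/10\rfloor}(2Q)^{-0.9k}\le2^{k/2}(2Q)^{-0.9k}\le(2Q)^{-0.4k}
\]
of the signals. Thus $A^m\ge0.89\,(2Q)^{0.4k}\ge(2Q)^{0.2k}$, which proves the theorem.\qed

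\appendix
\section{Proof of Lemma~\ref{lem:recovery}}\label{sec:recovery}
Let $N$ be the least power of two larger than $2n_0$. In this appendix $\omega:=e^{2\pi\bi/N}$. We write a function on $\Z_N$ as $f(j)=\sum_n\wh f(n)\omega^{nj}$, so that $\|\wh f\|^2$ is the mean of $|f|^2$. The lemma follows by iterating a procedure of constant accuracy.

\begin{claim}\label{clm:round}
There is an algorithm that reads $f$ on $O(\log(2+N/K))$ nonadaptively chosen arithmetic progressions of length $O(K)$, spends $O(\log^2(K+N))$ time per sample, and outputs an $O(K)$-sparse vector $z$. For every $2K$-sparse vector $r$,
\[
\big(\E\|z-r\|^2\big)^{1/2}\le\|\wh f-r\|+\|\wh f\|/4.
\]
\end{claim}

\begin{proofof}{Lemma~\ref{lem:recovery}}
Rescale so that $|J|=1$, and extend $g$ periodically. Draw $t_0$ uniformly from $[0,1]$ and put $f_0(j):=g(t_0+j/N)$. View $p^\circ_n:=p_ne^{2\pi\bi nt_0}$ as a vector on $\Z_N$, and let $\Delta:=\|\wh{f_0}-p^\circ\|$. Each point $t_0+j/N$ is uniform modulo $1$, so $\E\Delta^2=\|a-p\|^2$. Now condition on $t_0$.

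Start from $p^{(0)}:=0$. Apply Claim~\ref{clm:round}, with fresh randomness, to the function $f$ with $\wh f=\wh{f_0}-p^{(i)}$. Let $p^{(i+1)}$ keep the $K$ largest entries of $p^{(i)}+z$. Since $p^\circ$ is $K$-sparse,
\[
\|p^{(i+1)}-p^\circ\|\le2\|p^{(i)}+z-p^\circ\|.
\]
Use the claim with $r=p^\circ-p^{(i)}$. By Minkowski's inequality, the errors $\varepsilon_i:=(\E\|p^{(i)}-p^\circ\|^2)^{1/2}$ satisfy $\varepsilon_{i+1}\le2\Delta+(\Delta+\varepsilon_i)/2$. Hence $\varepsilon_L\le5\Delta+2^{-L}\|p\|$. We output $\tilde p_n:=p^{(L)}_ne^{-2\pi\bi nt_0}$ for $-N/2<n\le N/2$.

To sample $f$, we must evaluate a sum of $K$ exponentials along a progression. These values are the series coefficients of a sum of $K$ partial fractions, so Fact~\ref{fact:arith} gives the time bound.
\end{proofof}

\begin{proofof}{Claim~\ref{clm:round}}
Let $|\theta|_*$ be the distance from $\theta$ to $\Z$, and let $D_B(\theta):=\frac1B\sum_{j=0}^{B-1}e^{2\pi\bi j\theta}$. Then $|D_B(\theta)|\le\min\{1,1/(2B|\theta|_*)\}$. Also $|D_B(\theta)|^2\ge1/2$ when $|\theta|_*\le1/(4B)$.

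Let $\sigma$ be a uniform odd residue modulo $N$. For $n\not\equiv0$, the point $\sigma n/N$ is uniform modulo $1$ on the odd multiples of $1/N'$, for some power of two $N'\ge2$. So for every $B\ge1$,
\begin{equation}\label{eq:leak}
\E_\sigma\ \max_{|\theta|\le1/(4B)}\Big|D_B\Big(\frac{\sigma n}N+\theta\Big)\Big|^2\le\frac4{N'}\sum_{i\ge1}\min\Big\{1,\Big(\frac{N'}{Bi}\Big)^2\Big\}\le\frac8B.
\end{equation}

\emph{Hashing.} Let $B$ be the least power of two with $B\ge48\cdot64000K$. For $0\le\nu<2B$ and $a\in\Z_N$, define
\[
Y_\nu(a):=\frac1B\sum_{j=0}^{B-1}f(\sigma(a+j))\,e^{-\pi\bi\nu j/B}=\sum_n\wh f(n)\,\omega^{\sigma na}D_B\Big(\frac{\sigma n}N-\frac\nu{2B}\Big).
\]
For a given $a$, one progression and one FFT give all $2B$ values.

Fix $n$ with $\wh f(n)\ne0$, and put $m:=\sigma n$. Choose a bucket $\nu$ with $|m/N-\nu/(2B)|_*\le1/(4B)$. Then $Y_\nu(a)=\alpha\omega^{ma}+Z(a)$ with $|\alpha|^2\ge|\wh f(n)|^2/2$. By orthogonality in $a$ and \eqref{eq:leak}, $\E_\sigma\E_a|Z(a)|^2\le8\|\wh f\|^2/B$. Call $n$ \emph{isolated} if $\E_a|Z(a)|^2\le|\wh f(n)|^2/4000$. Markov's inequality gives
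\begin{equation}\label{eq:isolated}
|\wh f(n)|^2\cdot\Pr[n\text{ is not isolated}]\le32000\,\|\wh f\|^2/B.
\end{equation}

\emph{Location.} Let $M:=\max\{1,N/B\}$. Two values of $m$ in one bucket are at cyclic distance at most $N/(2B)<M$. So $\nu$ and $m\bmod M$ determine $m$, and hence $n$. Let $q$ be the least power of two with $q\ge\log_2(4M)$. Put $M_i:=\min\{q^i,M\}$ for $0\le i\le I:=\lceil\log_qM\rceil$.

In stage $i$, each bucket extends its residue modulo $M_{i-1}$ to a residue modulo $M_i$. There are at most $q$ choices $c$. One trial draws $a\in\Z_N$ and $j\in\Z_{M_i}$ uniformly, and sets $\beta:=jN/M_i$. It votes for every $c$ with
\[
\big|\arg\big(Y_\nu(a+\beta)\,\overline{Y_\nu(a)}\,\omega^{-c\beta}\big)\big|\le\pi/8.
\]
Each stage runs $O(\log q)$ independent trials, shared by all buckets. Each bucket keeps the choice with the most votes.

Suppose that $n$ is isolated. With probability at least $0.9$, both $|Z(a)|$ and $|Z(a+\beta)|$ are at most $|\alpha|/10$. In that event the correct choice gets a vote. In the same event, a wrong choice gets a vote only if $|\arg\omega^{(m-c)\beta}|\le\pi/4$. This condition has probability at most $1/2$, because $\omega^{(m-c)\beta}$ is uniform on a group of roots of unity of even order. So the correct choice gets a vote with probability at least $0.9$, and a wrong one with probability at most $0.6$.

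By Hoeffding's inequality and a union bound over $Iq\le q^2$ choices, the bucket finds $n$ with probability at least $47/48$. The total number of trials is $O(I\log q)=O(\log2M)$, and each takes $O(B\log B+Bq)$ time.

Let $\cL$ be the list of the at most $2B$ frequencies found, and let $A$ be the support of $r$. By \eqref{eq:isolated} and the choice of $B$,
\[
\E\sum_{n\in A\setminus\cL}|\wh f(n)|^2\le\Big(\frac1{48}+\frac{64000K}B\Big)\|\wh f\|^2\le\frac2{48}\|\wh f\|^2.
\]

\emph{Estimation.} Let $B':=768B$. Draw a fresh odd residue $\sigma'$ and a fresh uniform $a\in\Z_N$. Set $z_n:=0$ for $n\notin\cL$, and
\[
z_n:=\frac1{B'}\sum_{j=0}^{B'-1}f(a+\sigma'j)\,\omega^{-n(a+\sigma'j)}\qquad\text{for }n\in\cL.
\]
This is one multipoint evaluation of a polynomial. By orthogonality in $a$ and \eqref{eq:leak}, $\E|z_n-\wh f(n)|^2\le8\|\wh f\|^2/B'$ for each $n\in\cL$. The sum over $\cL$ is at most $\|\wh f\|^2/48$. Therefore $\E\|z-\wh f\cdot\mathbf 1_{\cL\cup A}\|^2\le\|\wh f\|^2/16$. Since $\|\wh f\cdot\mathbf 1_{\cL\cup A}-r\|\le\|\wh f-r\|$, the claim follows.
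\end{proofof}

\end{document}
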